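\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[Weyl's law and spectral shift function]{Weyl's Law up to the Zero-Point Energy and Spectral Shift Function for Systems via Sum Rules}
\author{Claude}
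\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P20, 81Q10, 81Q20, 81V55}
\keywords{Weyl's law, spectral shift function, matrix Schr\"odinger operators, Born--Oppenheimer approximation}

\begin{document}

\begin{abstract}
Let $V$ be a hermitian matrix-valued potential on $\R^n$, $n\ge3$, bounded from below and such that $\Delta V\le K$. We prove that, for all $h$ and $E$, the number of eigenvalues of $-h^2\Delta+V$ below $E$ lies between the Weyl volumes at the energies $E\pm C_nh\sqrt K$. The constant depends only on $n$: the size of the matrix, its eigenvalue crossings and its critical points play no role. We deduce the Weyl law with sharp remainder for molecules with Coulomb interactions. We also obtain it for the spectral shift function of matrix Schr\"odinger operators away from the thresholds, without any microhyperbolicity assumption. In dimension two the same method loses a factor $|\log h|^{1/2}$.
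\end{abstract}

\maketitle

\section{Introduction}

This paper is about the accuracy of Weyl's law for the Schr\"odinger operator with matrix-valued potential
\begin{equation}\label{P}
P(h)=-h^2\Delta\otimes I_N+V(x)\quad\text{in }L^2(\R^n;\mathbb C^N).
\end{equation}
In molecular physics, $x$ is the configuration of the nuclei and $h^2$ is the ratio of the electronic to the nuclear mass. The eigenvalues of $V(x)$ are the electronic levels, and in general they cross (see \cite{Je,KMSW}).

We consider two quantities: the eigenvalue counting function $\cN_h(E)$, and the spectral shift function $s_h(E)$ (SSF), which takes over its role in the continuous spectrum \cite{Ya}. Weyl's law approximates both by phase space volumes of order $h^{-n}$. The best possible remainder is $\cO(h^{1-n})$.

For smooth scalar potentials and non-critical energies, this remainder is classical (see \cite{HR,Iv1} for $\cN_h$, and \cite{RT,Ro} for $s_h$). Critical energies are reached by Ivrii's rescaling technique \cite{Iv1}, and the smoothness assumption was weakened in \cite{BI,Zi,Mi}. On $\R^n$, Mikkelsen \cite{Mi} obtains the sharp remainder for $\cN_h$ when $n\ge3$ and $V\in C^{1,1/2}$, and for the sum of the eigenvalues when $n\ge4$ and $V\in C^{2,1}$.

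For systems, the Hamilton flow breaks down at the crossings, and the sharp results rest on Ivrii's microhyperbolicity condition \cite{Iv1,Iv2,DS}. For \eqref{P} this condition can only fail at $\xi=0$. Rescaling near that set gives sharp local asymptotics if the dimension is large enough, with constants that depend on $N$ and on the derivatives of $V$. Assal, Dimassi and Fujii\'e \cite{ADF} proved the sharp Weyl formula for the SSF of a system under three assumptions: $V$ is smooth, its limit at infinity is scalar, and the energy is microhyperbolic.

Estimates that are uniform in the matrix structure have come from other methods, and are less precise. The Lieb--Thirring and Cwikel--Lieb--Rozenblum bounds \cite{LW,FLS} are one-sided. Coherent states \cite{Li} are two-sided, but they locate $\cN_h$ only up to an energy shift of order $h^{1/2}$. Gradient corrections \cite{Na} also give remainders that are not of the sharp order.

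In the first part of this work we show that sharpness and uniformity hold together. If $n\ge3$ and $\Delta V\le K$, then
$$
\cW_h(E-C_nh\sqrt K)\le\cN_h(E)\le\cW_h(E+C_nh\sqrt K)
$$
for all $N$, $h$ and $E$, where $\cW_h$ is the Weyl volume (Theorem \ref{main}). In other words, every eigenvalue is given by Weyl's rule up to a constant times the zero-point energy of a harmonic oscillator with the same bound on $\Delta V$. Since $N$ does not enter, the inequality passes to operator-valued potentials. This yields the sharp Weyl law for the full Coulomb Hamiltonian of a molecule, with no gap or crossing assumption (Corollary \ref{mol}).

In the second part we remove the three assumptions of \cite{ADF} listed above. For $n\ge3$ and any short-range $C^2$ potential, the SSF satisfies the sharp Weyl formula at all energies other than the thresholds (Theorem \ref{ssf}). For $n=2$ we fall short by a factor $|\log h|^{1/2}$. For the SSF we remove this factor under a weak condition, satisfied by all analytic potentials and at all microhyperbolic energies.

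As in \cite{ADF}, the method is stationary, but it uses neither pseudodifferential calculus nor a diagonalization of $V$. It relies on commutator sum rules in the spirit of Harrell and Stubbe \cite{HS,St}; see \cite{CL} for related commutator estimates, and \cite{LS} for second order trace comparisons by Hilbert--Schmidt norms. The multiscale localization of eigenvalue sums follows the pattern of \cite{SS}, carried out here in the momentum variable. We also use Fock's stereographic projection of momentum space \cite{Fo}.

Section \ref{s2} contains the statements and a sketch of the method. The counting function is treated in Section \ref{s3} and the SSF in Section \ref{s4}. The appendix contains an approximation argument and a regularity property of Coulomb Hamiltonians.

\textbf{Notations:} $\mathcal H_N$ is the space of hermitian $N\times N$ matrices, and $\omega_n$ is the area of $\mathbb S^{n-1}$. We write $\langle x\rangle=(1+x^2)^{1/2}$, $t_\pm=\max(\pm t,0)$ and $D=-i\nabla$. Spectral projections are denoted by $\one(A<t)$, and so on. In operator formulas, a function $a(\xi)$ stands for the multiplier $a(D)$.

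\section{Statement of the results}\label{s2}

\subsection{Weyl inequalities for Schr\"odinger systems}

Let $n\ge2$, and let $V\in L^1_{\rm loc}(\R^n;\mathcal H_N)$ satisfy $V\ge E_{\min}$ for some real number $E_{\min}$. Denote its eigenvalues by $e_1(x)\le\dots\le e_N(x)$. The operator $P(h)$ is defined by closing its quadratic form on $C_0^\infty$. We set $\cN_h(E)=\rank\one(P(h)<E)$ and
$$
\cW_h(E)=\frac1{(2\pi h)^n}\iint\rank\one(\xi^2+V(x)<E)\,dx\,d\xi
=\frac{\omega_n}{n(2\pi h)^n}\sum_k\int(E-e_k(x))_+^{n/2}dx .
$$
Both may be infinite. Our only assumption is that, for some $K>0$,
\begin{equation}\label{H}
\Delta(V(x)z,z)\le K|z|^2\quad\text{in }\mathcal D'(\R^n),\quad\forall z\in\mathbb C^N .
\end{equation}

\begin{theorem}[Weyl inequalities]\label{main}
There is a constant $C_n$, depending only on $n$, such that \eqref{H} implies
\begin{equation}\label{weyl}
\cW_h(E-\eps)\le\cN_h(E)\le\cW_h(E+\eps)\qquad\forall h>0,\ \forall E\in\R,
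\end{equation}
with
$$
\eps=C_nh\sqrt K\quad(n\ge3),\qquad
\eps=C_nh\sqrt K\,\log^{1/2}\Big(2+\frac{(E-E_{\min})_+}{h\sqrt K}\Big)\quad(n=2).
$$
The same holds if $V$ is a bounded, norm-continuous function whose values are self-adjoint operators on a separable Hilbert space.
\end{theorem}

If $n\ge3$ and $e_1(x)\to\infty$ at infinity, it follows that the $j$-th eigenvalue of $P(h)$ is within $C_nh\sqrt K$ of the solution of $\cW_h(E)=j$, for every $j$. Theorem \ref{main} is derived from a trace formula whose remainder has the sharp order $h^{2-n}$.

\begin{theorem}[Sums of eigenvalues]\label{sums}
Let $n\ge3$. Assume \eqref{H} and that $e_1(x)\to\infty$ as $|x|\to\infty$. Then, for all $h$ and $E$,
$$
\Big|\tr(P(h)-E)_--\int_{-\infty}^E\cW_h(t)\,dt\Big|\le C_nh^2K\,\cW_h'(E+2h\sqrt K).
$$
\end{theorem}

\subsection{Application to molecules}

Now let $V(x)\ge1$ be self-adjoint operators, possibly unbounded, on a separable Hilbert space. Let $P(h)$ be the operator of the form $\int h^2|\nabla u|^2+|V^{1/2}u|^2$ on its natural domain, which we suppose dense. We replace \eqref{H} by the following condition:
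\begin{equation}\label{H2}
\text{for all }f\in C_0^\infty(\R),\text{ the map }x\mapsto f(V(x))\text{ and its gradient are Lipschitz in norm.}
\end{equation}

\begin{theorem}\label{op}
Let $n\ge3$ and assume \eqref{H2}. For every $E_0$ there is $C$ such that \eqref{weyl} holds with $\eps=Ch$, for all $E\le E_0$ and all small $h$.
\end{theorem}

Consider a molecule with $p\ge2$ distinguishable nuclei, of charges $Z_l>0$ and masses proportional to $h^{-2}$, and with finitely many electrons. After separation of the centre of mass, its Hamiltonian is (see \cite{Je,KMSW})
$$
P_{\rm mol}(h)=-h^2\Delta_x+V(x)-ch^2\Big(\sum_i\nabla_{y_i}\Big)^2,\qquad x\in\R^n,\quad n=3p-3,
$$
$$
V(x)=-\sum_i\Delta_{y_i}-\sum_{i,l}\frac{Z_l}{|y_i-R_l|}+\sum_{i<j}\frac1{|y_i-y_j|}+\sum_{l<m}\frac{Z_lZ_m}{|R_l-R_m|}.
$$
Here $c>0$, the nuclear positions $R_l\in\R^3$ are linear functions of $x$, and $V(x)$ acts on antisymmetric functions of the electronic variables. The volume $\cW_h$ is then built from all the Born--Oppenheimer surfaces.

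\begin{corollary}[Molecules]\label{mol}
The conclusion of Theorem \ref{op} holds for the counting function of $P_{\rm mol}(h)$. In particular, if $E_0<E_1$ and $\cW_h(E_1)<\infty$, then
$$
\cN_h(E)=\cW_h(E)+\cO(h^{1-n})\quad\text{uniformly for }E\le E_0 .
$$
\end{corollary}

\subsection{Application to the spectral shift function}

Let $V\in C^2(\R^n;\mathcal H_N)$ and $V_\infty\in\mathcal H_N$ satisfy, for some $\mu>n$,
\begin{equation}\label{SR}
\|\partial^\alpha(V(x)-V_\infty)\|\le C\langle x\rangle^{-\mu-|\alpha|},\qquad|\alpha|\le2 .
\end{equation}
The eigenvalues $e_{k,\infty}$ of $V_\infty$ are the thresholds. Put $P_0(h)=-h^2\Delta+V_\infty$. The SSF vanishes near $-\infty$ and satisfies
$$
\langle s_h',f\rangle=\tr\big(f(P(h))-f(P_0(h))\big),\qquad f\in C_0^\infty(\R).
$$
We have chosen the sign for which $s_h=\cN_h$ below the essential spectrum. Let
$$
a_0(E)=\frac{\omega_n}n\sum_{k=1}^N\int\Big((E-e_k(x))_+^{n/2}-(E-e_{k,\infty})_+^{n/2}\Big)dx .
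$$

\begin{theorem}[Weyl asymptotics of the SSF]\label{ssf}
Assume \eqref{SR}, and let $I$ be a compact interval containing no threshold. Then, as $h\searrow0$,
$$
\big\|s_h-(2\pi h)^{-n}a_0\big\|_{L^\infty(I)}=
\begin{cases}\cO(h^{1-n})&\text{if }n\ge3,\\ \cO(h^{-1}|\log h|^{1/2})&\text{if }n=2.\end{cases}
$$
For $n=2$ the remainder is $\cO(h^{-1})$ if there is $\gamma\in\,]0,1]$ such that
\begin{equation}\label{Hol}
\sum_k{\rm meas}\{x;\ |e_k(x)-E|\le t\}\le Ct^\gamma\quad\text{for }E\in I\text{ and small }t>0.
\end{equation}
\end{theorem}

\subsection{Examples and further remarks}

For $V=Kx^2/2n$, the function $\cN_h$ is constant on intervals of length $h\sqrt{2K/n}$. Thus the order of $\eps$ in \eqref{weyl} is optimal for $n\ge3$, at high as well as at low energies.

Condition \eqref{H} holds with $K=2n$ for every vibronic model $V=x^2+\sum x_iB_i+B_0$, whatever the hermitian matrices $B_i$. It also holds with $K=2n$ for the singular potentials $\sum_i x_i^2+g\sum_{i<j}|x_i-x_j|^{-1}$, $x_i\in\R^3$, whatever $g\ge0$.

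At a microhyperbolic energy $E$, the eigenvalues of $V(x)$ close to $E$ locally increase at a positive rate in some direction, so \eqref{Hol} holds near $E$ with $\gamma=1$. Hence Theorem \ref{ssf} contains the Weyl formula of \cite{ADF} for $n\ge2$. Condition \eqref{Hol} also holds when $V$ is analytic, since $\det(V(x)-E)$ then vanishes to finite order only.

We do not treat $n=1$, and we do not know whether the logarithm is necessary for $n=2$.

\subsection{Outline of the proofs}

Take $h=K=1$. It is enough to compute $\tr(P-E)_-$ with an error $\cO(\cW')$, and then to take a difference quotient in $E$.

We split momentum space into dyadic shells $|\xi|\sim\rho$. On each shell we replace $\xi^2-E$ by a function $T(\xi)$ that is periodic in $\xi$. The operator $A=T(D)+V$ then has a finite trace, which is invariant under translations in both $x$ and $\xi$.

Invariance in $x$ gives a sum rule. The energy needed to translate the Fermi projection of $A$ by $y$ is a non-negative function $q(y)$, and $\Delta q$ is bounded above because of \eqref{H}. The sum rule shows that $A$ and $T(D)$ may be treated as commuting variables, up to an error controlled by $q$, when $T$ is deformed. Translating $T$ removes the singularity of the function $\lambda_-$. Flattening $T$ to a constant then produces the classical integral.

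A level at depth $u$ below $E$ thus contributes an error $\cO(\rho^{n-2})$ for each shell with $\rho^2\lesssim u$. The sum over the shells is $\cO(u^{n/2-1})$ when $n\ge3$, and this is the size of $\cW'$. The localization error has the same size. It is estimated by a second sum rule, in which the translations are replaced by functions of the stereographic projection of $\xi$.

The SSF is not monotone in $E$, but it is monotone in $V$. For it we take the difference quotient in $h$ instead of $E$, and we absorb the change of $h$ into the potential by a dilation.

\section{Proofs of the results on the counting function}\label{s3}

A dilation reduces Theorems \ref{main} and \ref{sums} to the case $h=K=1$. By Appendix \ref{A1}, it suffices to prove them for smooth periodic matrix potentials, with traces and $x$-integrals taken per period cell. In Subsections \ref{s31} and \ref{s32}, which will be used again for the SSF, $h=1$ but $K$ is arbitrary.

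\subsection{Periodic operators and localization in momentum}\label{s31}

Let $V\in C^2$ be $L\Z^n$-periodic with $\Delta V\le K$, and let $\Omega=[-L/2,L/2[^n$. For an operator $X$ commuting with the translations of $L\Z^n$, we denote by $\Tr X$ its trace per cell, that is, the mean of the traces of its Floquet fibres. We put $\|X\|_2^2=\Tr X^*X$ and
$$
\nu(J)=\int_\Omega\#\{k;\ e_k(x)\in J\}\,dx,\qquad\Cl(F)=(2\pi)^{-n}\iint F(\xi,e)\,d\xi\,d\nu(e).
$$
Then $\Tr(a(D)g(V))=\Cl(a(\xi)g(e))$. Replacing $L$ by a multiple multiplies all these quantities by the same factor, so we may do this freely. We shall use the following mean value inequality:
\begin{equation}\label{mv}
\text{if }q(0)=0\text{ and }\Delta q\le M\text{ in }\R^d,\text{ the mean of }q\text{ on }\{|y|=r\}\text{ is at most }Mr^2/2d .
\end{equation}

Let $H=w(D)(T(D)+V)w(D)$, with $T$ real and $w>0$, and let $\Pi=\one(H<0)$. For a function $a(\xi)$, put
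\begin{equation}\label{Q}
\cQ_H(a):=\Tr(\bar aHa\Pi)-\Tr(|a|^2H\Pi)=\|H_+^{1/2}a\Pi\|_2^2+\|H_-^{1/2}a(1-\Pi)\|_2^2 .
\end{equation}
We use this when $\Tr\Pi<\infty$, or when $H$ is bounded and $a$ has compact support. The second expression follows from $\Tr(|a|^2H_-)=\|H_-^{1/2}a\|_2^2$. It shows that $\cQ_H^{1/2}$ is a seminorm.

Suppose that $\Tr\Pi<\infty$ and that the $\psi_j(\xi)$ are real with $\sum\psi_j^2=1$. Then
\begin{align}
\Tr H_-&=-\sum_j\Tr(\psi_jH\psi_j\Pi)+\sum_j\cQ_H(\psi_j),\label{U}\\
\Tr H_-&\ge-\sum_j\Tr(\psi_jH\psi_j\Pi_j)\label{Lo}
\end{align}
for any finite family of periodic orthogonal projections $\Pi_j$. The first line is the definition of $\cQ_H$. The second holds because $0\le\sum\psi_j\Pi_j\psi_j\le1$.

We shall write $\psi_jH\psi_j=\phi A\phi$, with $\phi=w\psi_j$ and $A$ a bounded model operator. For every periodic orthogonal projection $\Pi'$ we have
\begin{equation}\label{model}
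-\Tr(\phi A\phi\,\Pi')\le\Tr(\phi^2A_-),\qquad-\Tr\big(\phi A\phi\,\one(A<0)\big)=\Tr(\phi^2A_-)-\cQ_A(\phi).
\end{equation}

The partition of unity is chosen as follows. Fix $\kappa\in\,]0,1/4[$ such that
\begin{equation}\label{kappa}
\tfrac n{n+2}(1+\kappa)^2<(1-\kappa)^2 .
\end{equation}
Let $\vartheta$ be smooth and non-decreasing, equal to $0$ on $[0,1]$ and to $\pi/2$ on $[1+\kappa,\infty[$. Given $\rho_0>0$, put $\rho_j=2^j\rho_0$ and
$$
\psi_0=\cos\vartheta(|\xi|/\rho_0),\qquad\psi_j=\sin\vartheta(|\xi|/\rho_{j-1})\cos\vartheta(|\xi|/\rho_j)\quad(j\ge1).
$$
Let $\tilde\psi_j$ be cutoffs at scale $\rho_j$, with values in $[0,1]$ and equal to $1$ on $\supp\psi_j$. We take them supported in $\{|\xi|\le2\rho_j\}$ and, for $j\ge1$, also in $\{|\xi|\ge(1-\kappa)\rho_{j-1}\}$.

Choose $\Lambda_j\in[10\rho_j,11\rho_j]$ with $\Lambda_jL\in2\pi\Z$; this is possible once $L\ge2\pi/\rho_0$. Given $T$ and $E$, let $T_j$ be the $\Lambda_j\Z^n$-periodic function equal to $\tilde\psi_jT+(1-\tilde\psi_j)(\rho_j^2-E)$ on the central cell. We call $A_j=T_j(D)+V$ the \emph{$j$-th model} of $T(D)+V$. It satisfies $\psi_jA_j\psi_j=\psi_j(T+V)\psi_j$.

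\subsection{A trace formula for the models}\label{s32}

\begin{proposition}\label{loc}
Let $\rho>0$ and $\Lambda\in[10\rho,11\rho]$, with $\Lambda L\in2\pi\Z$. Let $T$ be real, smooth and $\Lambda\Z^n$-periodic, and let $\phi\in C_0^\infty(\{|\xi|<4\rho\};\R)$. Assume that
$$
|\partial^\alpha(T-\min T)|\le C_\alpha\rho^{2-|\alpha|},\qquad|\partial^\alpha\phi|\le C_\alpha\rho^{-|\alpha|}.
$$
Put $A=T(D)+V$ and
$$
M=\rho^{n-2}\min\Big\{K\,\nu(]-\infty,-\min T[),\ \int_\Omega\tr|\Delta V|\,dx\Big\}.
$$
\begin{itemize}
\item[(i)] We have $\cQ_A(\phi)\le CM$.
\item[(ii)] If $g$ is smooth, $\supp g'''\subset[-\rho^2,0]$ and $|g^{(k)}|\le C_k\rho^{2-2k}$ for $k\ge3$, then
\begin{equation}\label{tf}
\big|\Tr(\phi^2g(A))-\Cl\big(\phi(\xi)^2g(T(\xi)+e)\big)\big|\le CM .
\end{equation}
\item[(iii)] If $|\nabla T|\ge\rho/2$ on $\supp\phi$, then \eqref{tf} holds for $g(\lambda)=\lambda_-$.
\end{itemize}
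The constant $C$ depends only on $n$ and on finitely many of the $C_\alpha$, $C_k$.
\end{proposition}

\begin{proof}
Replacing $V$ by $\rho^{-2}V(\cdot/\rho)$, we may assume that $\rho=1$. Let $\Gamma=(2\pi/\Lambda)\Z^n$ and $\mathcal B=[-\Lambda/2,\Lambda/2[^n$.

Let $\mathcal M$ be the algebra of bounded operators that commute with the translations of $L\Z^n$ and with the multiplications by $e^{il\cdot x}$, $l\in\Lambda\Z^n$. It contains $V$ and all bounded $\Lambda\Z^n$-periodic functions of $D$. Floquet theory in $x$ and in $\xi$ decomposes each $X\in\mathcal M$ into a family of matrices of size $N(\Lambda L/2\pi)^n$. The mean of their traces is
$$
\tau(X)=\Tr(\one_{\mathcal B}(D)X).
$$
This finite trace is invariant under conjugation by $e^{is\cdot x}$ and under $X\mapsto X^y:=e^{iy\cdot D}Xe^{-iy\cdot D}$, for all $s,y\in\R^n$. Note that $V^y=V(\cdot+y)$. We write $\|X\|_\tau^2=\tau(X^*X)$.

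\smallskip
\emph{Step 1: the energy of a translation.} Let $B=T'(D)+V-t$, where $t\le0$ and $T'\ge\min T$ is continuous and $\Lambda\Z^n$-periodic. Put $\Pi=\one(B<0)$. Since $\tau(B^y_-)=\tau(B_-)$, we have
\begin{equation}\label{q}
q(y):=\tau\big((V^y-V)\Pi\big)=\tau\big((B^y-B)\Pi\big)=\tau(B^y_+\Pi)+\tau\big(B^y_-(1-\Pi)\big).
\end{equation}
Both terms on the right are non-negative.

Moreover $\Delta q(y)=\tau((\Delta V)^y\Pi)$, which is at most $K\tau(\Pi)$ and at most $\tau(|\Delta V|)$. As $B\ge V+\min T$, the min-max principle gives $\tau(\Pi)\le C\nu(]-\infty,-\min T[)$. Thus $\Delta q\le CM$, and by \eqref{mv},
\begin{equation}\label{qm}
\text{the mean of }q\text{ on }\{|y|=r\}\text{ is at most }CMr^2 .
\end{equation}

\smallskip
\emph{Step 2: proof of (i).} By Poisson's formula,
$$
\phi_y(\xi):=\sum_{l\in\Lambda\Z^n}e^{-il\cdot y}\phi(\xi+l)=\Lambda^{-n}\sum_{m\in\Gamma}\hat\phi(y+m)e^{i(y+m)\cdot\xi}.
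$$
Let $X,Y\ge0$ belong to $\mathcal M$. The second expression and the Cauchy--Schwarz inequality give
$$
\phi_yY\phi_y^*\le C\sum_{m\in\Gamma}\langle y+m\rangle^{-n-3}Y^{y+m}.
$$
By the first expression, the mean of the left side over $y\in\R^n/\Gamma$ is $Z=\sum_l\phi(D+l)Y\phi(D+l)$. Since $\supp\phi\subset\mathcal B$, we have $\tau(XZ)=\Tr(X\phi Y\phi)$. Hence
$$
\Tr(X\phi Y\phi)\le C\int\langle y\rangle^{-n-3}\tau(X^yY)\,dy .
$$
Take $B=A$, apply this to $(X,Y)=(A_+,\Pi)$ and to $(A_-,1-\Pi)$, and add. By \eqref{Q}, \eqref{q} and \eqref{qm},
$$
\cQ_A(\phi)\le C\int\langle y\rangle^{-n-3}q(y)\,dy\le CM .
$$

\smallskip
\emph{Step 3: a bound on matrix elements.} Let $B$ be as in Step 1. In each fibre, let $\lambda_j$ be the eigenvalues of $T'(D)+V$, and let $X_{jk}$ be the entries of $X\in\mathcal M$ in an orthonormal eigenbasis. We write $\sum'$ for a sum over $j,k$ followed by the mean over the fibres. Define the seminorm $\cS_t$ by
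\begin{align*}
\cS_t(X)^2&={\sum}'|X_{jk}|^2\min(|\lambda_j-t|,|\lambda_k-t|)\,\one_{\{(\lambda_j-t)(\lambda_k-t)<0\}}\\
&=\int_0^\infty\Big(\|\one(B>u)X\one(B<-u)\|_\tau^2+\|\one(B>u)X^*\one(B<-u)\|_\tau^2\Big)du .
\end{align*}
We claim that
\begin{equation}\label{S}
\cS_t(e^{im\cdot D})^2\le CM|m|^2,\qquad m\in\Gamma,\ t\le0 .
\end{equation}
Indeed, for every $y\in\R^n$,
\begin{align*}
\|\one(B>u)e^{im\cdot D}\one(B<-u)\|_\tau&=\|\one(B>u)\one(B^m<-u)\|_\tau\\
&\le\|\one(B>u)\one(B^y<0)\|_\tau+\|\one(B^y\ge0)\one(B^m<-u)\|_\tau .
\end{align*}
The integral over $u>0$ of the square is therefore at most
$$
2\tau\big(B_+\one(B^y<0)\big)+2\tau\big(B_-^m\one(B^y\ge0)\big)\le2q(-y)+2q(m-y).
$$
Average over $|y|\le|m|$. Since $q\ge0$, both means are bounded by $2^n$ times the mean of $q$ on the centred ball of radius $2|m|$. Now \eqref{qm} gives \eqref{S}, the term with $X^*$ corresponding to $-m$. By Fourier expansion, it follows that $\cS_t(b(D))\le C\sqrt M$ for periodic $b$ in a bounded subset of $C^{n+2}$.

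\smallskip
\emph{Step 4: deformation of the kinetic energy.} Let $T_s\ge\min T$ be a smooth family of periodic functions, with $\dot T_s=\partial_sT_s$ bounded in $C^{n+2}$. Put $A^{(s)}=T_s(D)+V$. For $\Psi(\xi,\lambda)=\sum_{m\in\Gamma}e^{im\cdot\xi}\Psi_m(\lambda)$, set
$$
\cI_s(\Psi)=\sum_m\tau\big(e^{im\cdot D}\Psi_m(A^{(s)})\big).
$$
In our applications this series and its derivative converge absolutely. Suppose that each $\Psi_m'''$ is a measure supported in $]-\infty,0]$, and let $\|\Psi_m'''\|$ be its total variation. We claim that
\begin{equation}\label{def}
\Big|\frac d{ds}\cI_s(\Psi)-\cI_s(\dot T_s\,\partial_\lambda\Psi)\Big|\le CM\sum_m|m|\,\|\Psi'''_m\| .
\end{equation}

Let $a=e^{im\cdot D}$, $b=\dot T_s(D)$ and $g=\Psi_m$. First order perturbation theory for matrices gives
$$
\frac d{ds}\tau\big(a\,g(A^{(s)})\big)={\sum}'a_{kj}b_{jk}\frac{g(\lambda_j)-g(\lambda_k)}{\lambda_j-\lambda_k},
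$$
where the quotient means $g'(\lambda_j)$ if $\lambda_j=\lambda_k$. Since $a$ and $b$ commute, we also have
$$
\tau\big(ab\,g'(A^{(s)})\big)={\sum}'a_{kj}b_{jk}\frac{g'(\lambda_j)+g'(\lambda_k)}2 .
$$
For $\lambda<\lambda'$, the error in the trapezoidal rule is
$$
\frac{g'(\lambda)+g'(\lambda')}2-\frac{g(\lambda')-g(\lambda)}{\lambda'-\lambda}
=\int_{]\lambda,\lambda'[}\frac{(t-\lambda)(\lambda'-t)}{2(\lambda'-\lambda)}\,g'''(dt).
$$
The kernel is at most $\min(t-\lambda,\lambda'-t)$. By the Cauchy--Schwarz inequality, the two sums therefore differ by at most $\int\cS_t(a)\cS_t(b)\,|g'''|(dt)$. Step 3 now gives \eqref{def}.

\smallskip
\emph{Step 5: proof of (ii).} For a smooth periodic function $a$, put
$$
\cE(a,g)=\tau\big(a(D)g(A)\big)-\Cl\big(\one_{\mathcal B}(\xi)a(\xi)g(T(\xi)+e)\big).
$$
The left side of \eqref{tf} is $|\cE(a_1,g)|$, where $a_1$ is the periodization of $\phi^2$. We prove more generally that
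\begin{equation}\label{smooth}
\cE(a,g)=\cO(M)\quad\text{if }\supp g'''\subset[-1,0]\text{ and }a,g'''\text{ are bounded in }C^{n+2}.
\end{equation}
For $0\le s\le1$, take
$$
T_s=\min T+s(T-\min T),\qquad\Psi^s(\xi,\lambda)=a(\xi)\,g\big(\lambda+T(\xi)-T_s(\xi)\big).
$$
Then $\partial_s\Psi^s+\dot T_s\partial_\lambda\Psi^s=0$. Since $0\le T-T_s\le C$, the function $\partial_\lambda^3\Psi^s$ is supported in $\{-C\le\lambda\le0\}$, and it has $n+2$ bounded derivatives in $\xi$. Hence \eqref{def} gives $\frac d{ds}\cI_s(\Psi^s)=\cO(M)$.

At $s=1$ we have $\cI_1(\Psi^1)=\tau(a\,g(A))$. At $s=0$ the operator $A^{(0)}=\min T+V$ is a multiplication operator, so $\cI_0(\Psi^0)$ is exactly the classical term. This proves \eqref{smooth}.

\smallskip
\emph{Step 6: proof of (iii).} Let $\chi$ be a smooth periodic vector field, and let $g'''$ be a finite measure supported in $[-1,0]$. Let $T_s$ and $\chi_{i,s}$ be the translates of $T$ and $\chi_i$ by $s$ in the variable $\xi_i$. Conjugation by $e^{isx_i}$ shows that $\cI_s(\chi_{i,s}\otimes g)$ does not depend on $s$. Differentiate at $s=0$, use \eqref{def} and sum over $i$. The corresponding classical expression is the integral of a divergence in $\xi$, so it vanishes. We obtain
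\begin{equation}\label{transport}
\cE(\operatorname{div}\chi,g)+\cE(\chi\cdot\nabla T,g')=\cO(M).
\end{equation}

Fix $\zeta\in C_0^\infty(]-1,1[)$ equal to $1$ near $0$, and let $g_k=\zeta(\lambda)\lambda_-^k/k!$. For $k\ge1$, the function $g_{k+1}'+g_k$ belongs to $C_0^\infty(]-1,0[)$, and $g'''_{k+1}$ is a finite measure supported in $[-1,0]$. Starting from $a_1$, define
$$
\chi^{(k)}=a_k\frac{\nabla T}{|\nabla T|^2},\qquad a_{k+1}=\operatorname{div}\chi^{(k)} .
$$
These functions are supported in $\supp a_1$ and have bounded derivatives. By \eqref{transport} and \eqref{smooth},
$$
\cE(a_k,g_k)=\cE(a_{k+1},g_{k+1})+\cO(M).
$$
For $k=n+6$, the function $g_k$ is smooth enough for \eqref{smooth} to apply. Hence $\cE(a_1,g_1)=\cO(M)$. Finally, \eqref{smooth} also applies to $\lambda_--g_1$.
\end{proof}

\subsection{The localization error}

Until the end of Subsection \ref{s35} we take $K=1$, $H=D^2+V-E$ and $\Pi=\one(H<0)$.

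\begin{lemma}\label{ims}
There is $C_0$, depending only on $n$ and not on $\rho_0$, such that
$$
\sum_{j\ge0}\cQ_H(\psi_j)\le C_0\Tr\big((\rho_0^2+D^2)^{-1}\Pi\big).
$$
\end{lemma}

\begin{proof}
Fix $j$. Let $\sigma(\xi)=(2\rho_j\xi,\xi^2-\rho_j^2)/(\xi^2+\rho_j^2)\in\mathbb S^n$ and $r_j(\xi)=2\rho_j/(\rho_j^2+\xi^2)$. Then
$$
|\sigma(\xi)-\sigma(\eta)|^2=r_j(\xi)r_j(\eta)|\xi-\eta|^2 .
$$
In the Fourier representation, this identity says that
$$
\sum_{i=1}^{n+1}[\sigma_i,[\sigma_i,V]]=-r_j(\Delta V)r_j .
$$
For $y\in\R^{n+1}$, put
$$
q(y)=\cQ_H(e^{iy\cdot\sigma})=\Tr\big((e^{-iy\cdot\sigma}Ve^{iy\cdot\sigma}-V)\Pi\big).
$$
Then $q\ge0$, $q(0)=0$, and
$$
\Delta q(y)=\Tr\big(e^{-iy\cdot\sigma}r_j(\Delta V)r_je^{iy\cdot\sigma}\Pi\big)\le\Tr(r_j^2\Pi).
$$

We can write $\psi_j=\Phi\circ\sigma$, where $\Phi\in C_0^\infty(\R^{n+1})$ is one of two fixed functions, according as $j=0$ or $j\ge1$. Express $\Phi$ as a Fourier integral. Since $\cQ_H^{1/2}$ is a seminorm, the Cauchy--Schwarz inequality and \eqref{mv} give
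$$
\cQ_H(\psi_j)\le C\int_{\R^{n+1}}\langle y\rangle^{-n-4}q(y)\,dy\le C\Tr(r_j^2\Pi).
$$
It remains to note that $\sum_{j\ge0}r_j(\xi)^2\le C(\rho_0^2+\xi^2)^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{sums}}

Put
$$
R(E)=\Tr(D^2+V-E)_-,\qquad F(u)=(2\pi)^{-n}\int(u-\xi^2)_+\,d\xi .
$$
Define $\ell(u)=0$ for $u<-1$. For $u\ge-1$, define $\ell(u)=(2+u)^{n/2-1}$ if $n\ge3$, and $\ell(u)=\log(3+u)$ if $n=2$. Below, $u$ always stands for $E-e$. Theorem \ref{sums} follows from the next proposition. The positive part in its lower bound is needed only for Theorem \ref{main}.

\begin{proposition}\label{riesz}
For $n\ge2$ there is $C$, depending only on $n$, such that
$$
\int\big(F(u)-C\ell(u)\big)_+\,d\nu\le R(E)\le\int\big(F(u)+C\ell(u)\big)\,d\nu .
$$
\end{proposition}

\begin{proof}
\emph{Upper bound.} Fix $\rho_0^2=\max(C_0,25)$ and let $T=\xi^2-E-C_0(\rho_0^2+\xi^2)^{-1}$. By \eqref{U} and Lemma \ref{ims},
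$$
R(E)\le-\sum_j\Tr\big(\psi_j(T+V)\psi_j\Pi\big).
$$
For $j\ge1$, the model $A_j$ satisfies the assumptions of Proposition \ref{loc}(iii) with $\rho=\rho_j$, and $\min T_j\ge\rho_j^2/10-E$. By \eqref{model}, the $j$-th term is at most
$$
\Cl\big(\psi_j^2(T+e)_-\big)+C\rho_j^{n-2}\nu(\{u>\rho_j^2/10\}).
$$
For $j=0$ we use $T\ge-E-1$. This bounds the term by
$$
\Cl\big(\psi_0^2(u+1)_+\big)\le\Cl\big(\psi_0^2(T+e)_-\big)+C\nu(\{u>-1\}).
$$
Now $\sum_{\rho_j^2<10u}\rho_j^{n-2}\le C\ell(u)$, and
$$
0\le(2\pi)^{-n}\int(T+e)_-\,d\xi-F(u)\le C\int_{\xi^2<u+1}\frac{d\xi}{1+\xi^2}\le C\ell(u).
$$
Summing over $j$ gives the upper bound.

\emph{Lower bound.} Now let $T=\xi^2-E$, and let $\rho_0\ge1$ be a constant to be chosen. Put $u_0=(1-\kappa)^2\rho_0^2$. We use \eqref{Lo}.

For $j\ge1$, take $\Pi_j=\one(A_j<0)$, which vanishes for large $j$. By \eqref{model} and Proposition \ref{loc}(i),(iii), the $j$-th term is at least
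$$
\Cl\big(\psi_j^2(u-\xi^2)_+\big)-C\rho_j^{n-2}\nu(\{u>4^{j-1}u_0\}).
$$
For $j=0$, take $A=V-E+u_0$ and $\Pi_0=\one(A<0)$. These are multiplication operators, and $H=A+D^2-u_0$. By \eqref{model} and Proposition \ref{loc}(i),
\begin{align*}
-\Tr(\psi_0H\psi_0\Pi_0)&=\Cl\big(\psi_0^2(u-\xi^2)\one_{\{u>u_0\}}\big)-\cQ_A(\psi_0)\\
&\ge\Cl\big(\psi_0^2(u-\xi^2)\one_{\{u>u_0\}}\big)-C\rho_0^{n-2}\nu(\{u>u_0\}).
\end{align*}
The constants here do not depend on $\rho_0$. Thus $R(E)\ge\int G(u)\,d\nu$, where $G(u)=0$ for $u\le u_0$, and for $u>u_0$,
$$
G(u)=(2\pi)^{-n}\int\Big(\psi_0^2(u-\xi^2)+(1-\psi_0^2)(u-\xi^2)_+\Big)d\xi-C\sum_{j\ge0,\ \rho_j^2\le8u}\rho_j^{n-2}.
$$

The function $\psi_0^2$ is radial, non-increasing and supported in $\{|\xi|\le(1+\kappa)\rho_0\}$. By \eqref{kappa}, the mean of $\xi^2$ with respect to $\psi_0^2\,d\xi$ is at most $(1-c)u_0$, with $c=c(n)>0$. So the first term of $G(u)$ is at least $c'\rho_0^nu$ for $u>u_0$, and it equals $F(u)$ for $u\ge4\rho_0^2$. In both ranges it is at least $c''u^{1+n/2}$.

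The sum in $G(u)$ is at most $Cu^{n/2}\rho_0^{-2}$. Hence $G\ge0$ if we fix $\rho_0=\rho_0(n)$ large enough. With this choice we also have $G\ge F-C\ell$, and the lower bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s35}

We have $R(E)=\int_{-\infty}^E\cN_1$ and $\cW_1(E)=\int F'(u)\,d\nu$, where $F'(u)=c_nu_+^{n/2}$ and $c_n=(2\pi)^{-n}\omega_n/n$. Since $n\ge2$,
\begin{equation}\label{cvx}
F'(a)-F'(a-d)\ge c_n\min(a,d)\,a^{n/2-1},\qquad a,d>0 .
\end{equation}
Let $\eps\ge4$. Put $\ell_*=1$ if $n\ge3$, and $\ell_*=\log(3+(E-E_{\min})_++\eps)$ if $n=2$. For all arguments $v\ge-1$ that occur below, we have $\ell(v)\le\ell_*(2+v)^{n/2-1}$. We choose $\eps$ so that $\eps^2\ge C'\ell_*$, with $C'=C'(n)$ large. This is possible with $\eps$ of the size stated in the theorem.

By Proposition \ref{riesz},
$$
\eps\,\cN_1(E)\le R(E+\eps)-R(E)\le\int\big(F(u+\eps)-F(u)+C\ell(u+\eps)+C\ell(u)\big)\,d\nu .
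$$
The integrand vanishes for $u<-\eps-1$. For the other values of $u$, by \eqref{cvx}, it is at most
$$
\eps F'(u+\eps)+C\ell_*(u+3\eps)^{n/2-1}\le\eps F'(u+3\eps).
$$
Hence $\cN_1(E)\le\cW_1(E+3\eps)$.

In the other direction,
$$
\eps\,\cN_1(E)\ge R(E)-R(E-\eps)\ge\int\big((F-C\ell)_+(u)-(F+C\ell)(u-\eps)\big)\,d\nu .
$$
For $u<\eps-1$, the integrand is non-negative and $F'(u-\eps)=0$. For $u\ge\eps-1\ge3\eps/4$, again by \eqref{cvx}, it is at least
$$
\tfrac\eps2F'(u-\eps)+\tfrac\eps2F'(u-\tfrac\eps2)-C\ell_*u^{n/2-1}\ge\eps F'(u-\eps).
$$
Hence $\cN_1(E)\ge\cW_1(E-\eps)$. \qed

\subsection{Proofs of Theorem \ref{op} and Corollary \ref{mol}}

We may assume that $1\le E\le E_0$. Let $f$ be smooth and non-decreasing, with $f(t)\le t$ everywhere, $f(t)=t$ for $t\le E_0+3$, and $f$ constant for large $t$. By \eqref{H2}, Theorem \ref{main} applies to $\tilde P=-h^2\Delta+f(V)$. The Weyl volumes of $\tilde P$ and $P(h)$ agree below $E_0+3$. Since $\tilde P\le P(h)$, the upper bound follows.

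For the lower bound, let $\Theta=\theta(V)$, where $\theta\in C_0^\infty(]0,E_0+3[;\R)$ equals $1$ on $[1,E_0+2]$. Put
$$
\Pi=\one(\tilde P<E),\qquad X=(1-\Theta)\Pi,\qquad P'=-h^2\Delta+\max(f(V),E_0+1).
$$
Then $P'X=\tilde PX$. By \eqref{H2}, and because $h\nabla\Pi$ is bounded,
$$
Y:=P'X-X\tilde P\Pi=[h^2\Delta,\Theta]\Pi=\cO(h).
$$
Now $P'\ge E_0+1$ and $\tilde P\Pi\le E_0$. Therefore $X=\int_0^\infty e^{-tP'}Ye^{t\tilde P\Pi}dt=\cO(h)$, and then $\tilde PX=\cO(h)$.

For small $h$, the operator $\Theta$ is thus injective on the range of $\Pi$. For $u$ in this range we have $\Theta u=u-Xu$, so that
$$
(P(h)\Theta u,\Theta u)=(\tilde P\Theta u,\Theta u)\le(E+Ch)\|\Theta u\|^2 .
$$
Hence $\cN_h(E+2Ch)\ge\rank\Pi\ge\cW_h(E-Ch)$. Theorem \ref{op} is proved.

For a molecule, add a constant so that $V\ge1$. Condition \eqref{H2} is checked in Appendix \ref{A2}. The last term of $P_{\rm mol}(h)$ lies between $0$ and $Ch^2V(x)$, so that
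$$
P(h)\le P_{\rm mol}(h)\le(1+Ch^2)P(h).
$$
This gives the first assertion of Corollary \ref{mol}. The second follows because $h^n\cW_h$ is convex and independent of $h$, hence Lipschitz on $]-\infty,(E_0+E_1)/2]$. \qed

\section{Proofs of the results on the SSF}\label{s4}

We display the dependence on the potential by writing $s_h(E;V)$ and $a_0(E;V)$. The limit $V_\infty$ is fixed.

\subsection{Periodic approximation}

Let $V=V_\infty+v$ satisfy \eqref{SR}. Put $v_L=\sum_{m\in\Z^n}v(\cdot+Lm)$ and $V_L=V_\infty+v_L$. Let $s_h^L(E;V)$ be the difference of the counting functions per cell of $P_0(h)+v_L$ and $P_0(h)$.

\begin{lemma}\label{lim}
As $L\to\infty$, $s_h^L(\cdot\,;V)\to s_h(\cdot\,;V)$ in $\mathcal D'(\R)$, with bounds that are locally uniform in $h>0$. In particular, $s_h$ is a non-increasing function of $V$.
\end{lemma}

\begin{proof}
All these functions vanish on a common half-line $]-\infty,c[$, so it suffices to consider their derivatives. For $f\in C_0^\infty(\R)$, differentiating in the coupling constant and unfolding the sum over $m$ gives
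$$
\Tr\big(f(P_0+v_L)-f(P_0)\big)=\int_0^1\tr\big(v\,f'(P_0+sv_L)\big)\,ds .
$$
The same formula with $v$ in place of $v_L$ gives $\langle s_h',f\rangle$.

Write $f'(\lambda)=e^{-\lambda}g(\lambda)e^{-\lambda}$. Since $v_L\to v$ boundedly and locally uniformly, $g(P_0+sv_L)$ converges strongly. By the Dyson expansion, the kernels of $e^{-(P_0+sv_L)}$ converge pointwise and are bounded by a fixed Gaussian. Hence $\langle x\rangle^{-\mu/2}e^{-(P_0+sv_L)}$ converges in Hilbert--Schmidt norm, and the convergence in the lemma follows. The monotonicity holds for $s_h^L$ by the min-max principle, and it passes to the limit.
\end{proof}

\subsection{An averaged Weyl formula}

We treat the three cases of Theorem \ref{ssf} together, with the following parameters:
\begin{itemize}
\item if $n\ge3$, take $\eps=h$ and $\delta=0$;
\item if $n=2$, take $\eps=h|\log h|^{1/2}$ and $\delta=0$;
\item if $n=2$ and \eqref{Hol} holds, take $\eps=h$ and $\delta=\gamma/2$.
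\end{itemize}
Let $V^\pm=V\pm C_1\eps\langle x\rangle^{-\mu}$. By \eqref{SR}, we can fix $C_1$ so that, for small $h$,
\begin{equation}\label{dil}
V^-(\sqrt{1-t}\,x)\le V(x)\le V^+(\sqrt{1-t}\,x),\qquad|t|\le\eps .
\end{equation}

Let $4d$ be the distance from $I$ to the set of thresholds, and let $E\in I$. We apply Subsections \ref{s31} and \ref{s32} to the periodic potential $W(x)=V^\pm_L(hx)$, with either sign. Here $h$ is small, and $L$ is large depending on $h$. Uniformly in these parameters,
\begin{equation}\label{nu}
\int_\Omega\tr|\Delta W|\le Ch^{2-n},\qquad\nu([E-r,E+r])\le Ch^{-n}r^{2\delta}\quad(\eps\le r\le2d).
\end{equation}

Define $\rho_0$ by $\rho_0^{2+2\delta}=C_2\eps$, where $C_2$ is a large constant. Fix $\beta_0\in C_0^\infty(\{\xi^2<d\};[0,1])$ equal to $1$ near $0$, and put
$$
\beta=\beta_0(\xi)(\rho_0^2+\xi^2)^{-\delta},\qquad b=\xi^2+\beta,\qquad T^t=\xi^2-tb-E .
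$$
Finally, set
$$
n(t)=\Tr\one(T^t(D)+W<0),\qquad n_{\rm cl}(t)=\Cl\big(\one_{\{T^t+e<0\}}\big).
$$

\begin{lemma}\label{av}
For $|t_0|\le\eps$, we have $\big|\int_0^{t_0}(n(t)-n_{\rm cl}(t))\,dt\big|\le C\eps^2h^{-n}$.
\end{lemma}

\begin{proof}
Let $w=b^{-1/2}$ and $H^t=w(T^t+W)w=H^0-t$. In each fibre, $H^t$ and $T^t+W$ have the same finite number of negative eigenvalues. Hence $n(t)$ is the derivative of $\Tr H^t_-$. Likewise, $n_{\rm cl}(t)$ is the derivative of $\Cl(w^2(T^t+e)_-)$. It is therefore enough to prove that
\begin{equation}\label{goal}
\Tr H^t_--\Cl\big(w^2(T^t+e)_-\big)=\cO(\eps^2h^{-n}),\qquad|t|\le\eps .
\end{equation}

Choose $J$ such that $\rho_J$ is of order one and $T^t(\xi)+W(x)>0$ for $|\xi|\ge\rho_J$. We use the partition $\psi_0,\dots,\psi_J,\psi_\infty$, where $\psi_\infty=\sin\vartheta(|\xi|/\rho_J)$. Since $\psi_\infty H^t\psi_\infty\ge0$, the first term of index $\infty$ in \eqref{U} can be dropped. In \eqref{Lo} we take $\Pi_\infty=0$. With $\phi_j=w\psi_j$ and the models $A_j$ of $T^t+W$, we get from \eqref{model}
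\begin{equation}\label{glue}
-\sum_{j\le J}\cQ_{A_j}(\phi_j)\le\Tr H^t_--\sum_{j\le J}\Tr\big(\phi_j^2(A_j)_-\big)\le\sum_{j\le J}\cQ_{H^t}(\psi_j)+\cQ_{H^t}(\psi_\infty).
\end{equation}
We show that the error attached to the index $j$ is $\cO(h^{2-n}\rho_j^{n-2+\delta})$, apart from one extra term for $j=0$. This is enough, because in each of the three cases
$$
h^{2-n}\sum_{j\le J}\rho_j^{n-2+\delta}\le C\eps^2h^{-n}.
$$

\emph{The models.} For $|\xi|\le2\rho_j$ and $j=0$, and on $\supp\tilde\psi_j$ for $j\ge1$, we have
$$
|\partial^\alpha(t\beta)|\le C_\alpha C_2^{-1}\rho_j^{2-|\alpha|},\qquad|\partial^\alpha w|\le C_\alpha\rho_j^{\delta-|\alpha|}.
$$
So for $C_2$ large, Proposition \ref{loc} applies to $A_j$ and $\rho_j^{-\delta}\phi_j$, with $M\le Ch^{2-n}\rho_j^{n-2}$. Part (i) bounds $\cQ_{A_j}(\phi_j)$. For $j\ge1$, part (iii) compares $\Tr(\phi_j^2(A_j)_-)$ with its classical value.

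For $j=0$, choose smooth functions $g^-\le\lambda_-\le g^+$, varying on the scale $\rho_0^2$ and equal to $\lambda_-$ for $|\lambda|\ge\rho_0^2/2$. Part (ii) applies to $g^\pm$ after a constant is added to $T^t$, which does not affect our bound on $M$. By \eqref{nu}, the extra error is at most
$$
\Cl\big(\phi_0^2(g^+-g^-)(T^t+e)\big)\le C\rho_0^{2\delta+n+2}\,h^{-n}\rho_0^{4\delta}\le C\eps^2h^{-n}.
$$

\emph{The localization errors.} Let $\psi=\psi_j$ and $\rho=\rho_j$, or else $\psi=\psi_\infty-1$ and $\rho=\rho_J$. Put $v_h(x)=V^\pm(hx)-V_\infty$, $Y=[\psi,[\psi,v_h]]$ and $\Pi=\one(H^t<0)$. By \eqref{Q} and unfolding,
$$
\cQ_{H^t}(\psi)=-\tfrac12\Tr\big(w[\psi,[\psi,W]]w\,\Pi\big)=-\tfrac12\tr(wYw\,\Pi).
$$
Let $\chi$ be the indicator function of $\{|\xi|\le2\rho\}$. Then $(1-\chi)Y(1-\chi)=0$. As $w$ is bounded, the trace norm of $wYw$ is at most $C\|Y\chi w\|_{\rm tr}$.

Write $\delta_yv=v(\cdot+y)-v$. Then
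$$
Y=(2\pi)^{-2n}\iint\hat\psi(y)\hat\psi(z)\,(\delta_y\delta_zv_h)\,e^{i(y+z)\cdot D}\,dy\,dz .
$$
We use the Birman--Solomyak inequality \cite[Theorem 4.5]{Si}:
$$
\|G(x)a(D)\|_{\rm tr}\le C\|G\|_{\ell^1L^2}\|a\|_{\ell^1L^2},
$$
where $\|\cdot\|_{\ell^1L^2}$ is the sum of the $L^2$ norms over the unit cubes of a lattice. Rescaled by $\rho\ge h$, it shows that each second derivative of $v_h$, multiplied by $\chi w$, has trace norm at most $Ch^{2-n}\rho^{n+\delta}$. Since $\delta_y\delta_zv_h$ is an average of translates of $(y\cdot\nabla)(z\cdot\nabla)v_h$, and $\int|y||\hat\psi(y)|\,dy\le C/\rho$, we obtain
$$
\cQ_{H^t}(\psi)\le Ch^{2-n}\rho^{n-2+\delta}.
$$
Together with \eqref{glue}, these estimates prove \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{ssf}}

Let $|t|\le\eps$ and $h_t=h\sqrt{1-t}$, so that $T^t=(1-t)\xi^2-t\beta-E$. For $u\in\R$, compare the two sets
$$
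\{\xi;\ (1-t)\xi^2-t\beta<u\}\quad\text{and}\quad\{\xi;\ (1-t)\xi^2<u\}.
$$
They coincide if $|u|\ge2d$. If $|u|\le2d$, then on their symmetric difference we have
$$
|(1-t)\xi^2-u|\le\eps(\rho_0^2+\xi^2)^{-\delta}\le\rho_0^2/C_2 .
$$
There $\rho_0^2+\xi^2$ is comparable to $\rho_0^2+|u|$. Since $n\ge2$, the symmetric difference has volume $\cO(\eps(\rho_0^2+|u|)^{-\delta})$. By \eqref{nu}, the integral of this quantity over $\{|u|\le2d\}$ with respect to $\nu$ is $\cO(\eps h^{-n})$.

Let $n_0(t)$ be the counting function per cell of $(1-t)D^2+V_\infty$ at the energy $E$. It equals its classical value. The comparison above gives
$$
n_{\rm cl}(t)-n_0(t)=(2\pi h_t)^{-n}a_0^L(E)+\cO(\eps h^{-n}),
$$
where $a_0^L$ is the analogue of $a_0$ for $V_L^\pm$, integrated over one cell. As $L\to\infty$, $a_0^L$ converges to $a_0(\cdot\,;V^\pm)$ uniformly on $I$. Moreover $a_0(E;V^\pm)=a_0(E;V)+\cO(\eps)$, because $u_+^{n/2}$ is locally Lipschitz.

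Take the potential $V^-$ and $0\le t\le\eps$. Since $t\beta\ge0$, the min-max principle gives $s_{h_t}^L(E;V^-)\le n(t)-n_0(t)$. We integrate in $t$, use Lemma \ref{av}, and let $L\to\infty$ by Lemma \ref{lim}. This yields, in the sense of distributions in the interior of $I$,
$$
\frac1\eps\int_0^\eps s_{h_t}(E;V^-)\,dt\le(2\pi h)^{-n}a_0(E;V)+C\eps h^{-n}.
$$
On the other hand, by a dilation, \eqref{dil} and the monotonicity in Lemma \ref{lim},
$$
s_{h_t}(E;V^-)=s_h\big(E;V^-(\sqrt{1-t}\,\cdot)\big)\ge s_h(E;V).
$$
Hence $s_h\le(2\pi h)^{-n}a_0+C\eps h^{-n}$ almost everywhere on $I$.

For the potential $V^+$ and $-\eps\le t\le0$, all these inequalities are reversed, and we get the lower bound. \qed

\appendix

\section{Auxiliary facts on the potentials}

\subsection{Reduction to smooth periodic potentials}\label{A1}

Let $h=K=1$ and $E_{\min}=0$.

If $V$ is operator-valued, compress it by an increasing sequence of constant finite rank projections that tends strongly to the identity. This preserves \eqref{H}. By the min-max principle, $\cN_1$ and $\cW_1$ are the increasing limits of the corresponding quantities for the compressions. So we may assume that $V$ is a matrix.

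Similarly, $\cN_1$ and $\cW_1$ are the increasing limits, as $\eta\searrow0$, of the quantities associated with $V+\eta x^2$, for which $K=1+2n\eta$. So we may assume that $e_1(x)\to\infty$ at infinity.

For $k\in\mathbb N$, let $U$ be a non-negative radial mollification of $V$ at scale $1/k$, and let $G=(k+U)^{-1}$. Fix $\theta\in C_0^\infty(]-2,2[^n;[0,1])$ equal to $1$ on $[-1,1]^n$, and put $\theta_k=\theta(\cdot/k)$. Define
$$
V_k=k-k^2\theta_k^2G\quad\text{on }[-2k,2k]^n,
$$
and extend it periodically. This potential is smooth and non-negative. We have
$$
\Delta G=-G(\Delta U)G+2\sum_i(\partial_iG)G^{-1}(\partial_iG).
$$
Completing the square gives
$$
2\theta_k^2(\partial_iG)G^{-1}(\partial_iG)+4\theta_k(\partial_i\theta_k)\partial_iG\ge-2(\partial_i\theta_k)^2G .
$$
Since $\Delta U\le1$ and $0\le G\le1/k$, it follows that $\Delta V_k\le1+C/k$.

On the cell we have $V_k\ge kU(k+U)^{-1}$, with equality on $[-k,k]^n$. Thus $V_k\to V$ almost everywhere and in $L^1_{\rm loc}$. Moreover, for each $\lambda$ there is a ball outside which $V_k\ge\lambda$ on the cell, for all large $k$. The classical integrals therefore converge, by dominated convergence.

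The $j$-th Floquet eigenvalue of $-\Delta+V_k$ lies between the $j$-th Neumann and Dirichlet eigenvalues on the cell. Test functions in $C_0^\infty$ show that the upper limit of the Dirichlet eigenvalue is at most the $j$-th eigenvalue of $P(1)$. Rellich's theorem and Fatou's lemma show that the lower limit of the Neumann eigenvalue is at least that eigenvalue. Here we use that $C_0^\infty$ is dense in $\{u\in H^1;\ V^{1/2}u\in L^2\}$, as one sees by cutting off, truncating $|u|$ and mollifying.

Hence the sums of eigenvalues per cell converge, and so do the counting functions at every $E$ that is not an eigenvalue. The remaining values of $E$ follow by left continuity.

\subsection{Coulomb Hamiltonians satisfy \eqref{H2}}\label{A2}

This regularity is essentially due to Combes and Seiler \cite{CS}; we include the short argument. Write $V=V_{\rm el}+V_{\rm nuc}$, where $V_{\rm nuc}(x)\ge0$ is the repulsion between the nuclei. By Hardy's inequality, $V_{\rm el}(x)$ is bounded below uniformly in $x$. For a large constant $c$, the resolvent $(V_{\rm el}+c)^{-1}$ is uniformly bounded from $H^s$ to $H^{s+2}$ for $-2\le s\le0$.

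A derivative of $|y-R|^{-1}$ in $R$ is minus the derivative in $y$. Integrating by parts and using Hardy's inequality again, we see that
$$
\partial_xV_{\rm el}:H^1\to H^{-1}\quad\text{and}\quad\partial_x^2V_{\rm el}:H^2\to H^{-2}
$$
are uniformly bounded. These bounds remain uniform when the Coulomb potential is mollified. This justifies differentiating the resolvent twice.

Given $f\in C_0^\infty(\R)$, we have $f(V(x))=0$ wherever $V_{\rm nuc}(x)\ge c_f$, for some constant $c_f$. On the set $\{V_{\rm nuc}<c_f+1\}$, the function $V_{\rm nuc}$ has bounded derivatives. There, the first two derivatives of $(V(x)-z)^{-1}$ are $\cO(|\operatorname{Im}z|^{-3})$ in norm for bounded $z$. The Helffer--Sj\"ostrand formula \cite[Ch.~8]{DS},
$$
f(V)=\frac1\pi\int\bar\partial\tilde f(z)\,(V-z)^{-1}\,d\!\operatorname{Re}z\;d\!\operatorname{Im}z,
$$
in which $\tilde f$ is a compactly supported almost analytic extension of $f$, now gives \eqref{H2}.

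\end{document}
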